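\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Standing Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bphi}{\boldsymbol{\varphi}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\vect}[1]{\mathbf{#1}}

\begin{document}

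\title[Approximation on manifolds without monotonicity]{Khintchine's convergence theorem on manifolds without monotonicity and unipotent orbits in the space of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study simultaneous approximation on manifolds with an arbitrary approximating function $\psi$. Let $\cU$ be a smooth non-degenerate submanifold of $\R^n$ with $n\le5$, or a smooth non-degenerate hypersurface in any $\R^n$. We show that if $\sum\psi(q)^n$ converges, then almost no point of $\cU$ is $\psi$-approximable. For these manifolds, and in particular for all non-degenerate planar curves, this removes the monotonicity hypothesis from the theorems of Vaughan--Velani and Beresnevich--Yang. The proof attaches a lattice of rank $2n+1$ to each pair of points on a curve. We bound the mean number of its short vectors along long pieces of unipotent orbits, using linearization and representations of $\SL(2,\R)$.
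\end{abstract}
\maketitle

\section{Introduction}

\subsection{Well approximable vectors}
For $\vect x\in\R^n$, let $\langle\vect x\rangle$ be the distance from $\vect x$ to $\Z^n$ in the supremum norm. Given $\psi:\N\to[0,\infty)$ and $\bg\in\R^n$, put
\[
\cW(\psi,\bg):=\{\vect x\in\R^n:\ \langle q\vect x-\bg\rangle<\psi(q)\text{ for infinitely many }q\in\N\}.
\]
The points of $\cW(\psi):=\cW(\psi,\vect 0)$ are called $\psi$-approximable. The following law is due to Khintchine for monotonic $\psi$ and to Gallagher in general.

\begin{theorem}[see \cite{Gal}]
Let $n\ge2$. For every $\psi$, the set $\cW(\psi)$ is null if $\sum_q\psi(q)^n<\infty$, and has full measure otherwise.
\end{theorem}

A central aim of the subject is to transfer such laws to submanifolds. A submanifold $\cU\subset\R^n$ is \emph{non-degenerate} if, at almost every point, the partial derivatives of positive order of a local parametrization span $\R^n$.

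The badly approximable points of such manifolds are now well understood. Beresnevich \cite{Ber15} and Yang \cite{Yang} proved that they have full dimension. The winning property was proved for analytic curves by Beresnevich, Nesharim and Yang \cite{BNY}, and for analytic manifolds by Datta and Shao \cite{DS}. See also Wu \cite{Wu} for matrices.

For typical points, Kleinbock and Margulis \cite{KM} treated $\psi(q)=q^{-1/n-\epsilon}$. The divergence half of Khintchine's theorem was proved for planar curves in \cite{BDV} and for analytic manifolds in \cite{Ber12}. The convergence half was proved for planar curves by Vaughan and Velani \cite{VV}, and in general by Beresnevich and Yang.

\begin{theorem}[see \cite{BY}]\label{thm:BY}
Let $\cU\subset\R^n$ be non-degenerate. If $\psi$ is monotonic and $\sum_q\psi(q)^n<\infty$, then $\cW(\psi)\cap\cU$ is null in $\cU$.
\end{theorem}

A weighted version is given in \cite{BDY}. Monotonicity allows one to count rational points near $\cU$ with all the denominators of a dyadic block at once. An arbitrary $\psi$ may be supported on a sparse set of denominators, chosen to be as bad as possible for $\cU$.

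\begin{problem}\label{prob}
Does Theorem \ref{thm:BY} hold without monotonicity?
\end{problem}

The earlier approaches known to me estimate each denominator separately. This works for manifolds with enough dimension and curvature, see \cite{DRV}, \cite{BVVZ} and \cite{Sim}. For a general planar curve it would call for cancellation comparable to that conjectured in the circle problem. The only result for curves that I know is Huang's theorem for the parabola \cite{Huang}, which rests on Burgess's bound for character sums.

\subsection{Notation}
We write $\sharp S$ for cardinality, $m(\cdot)$ for Lebesgue measure on $\R$, $\|\cdot\|$ for the supremum norm, and $e(t)=e^{2\pi it}$. Smooth means $C^\infty$. For $G\subset[0,1]$, let $G(r)$ be the set of points of $[0,1]$ within distance $r$ of $G$. The constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on the dimension, the curve and any parameter shown as a subscript.

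For $0<w\le1$, we fix a division of $[0,1]$ into equal intervals of length between $w$ and $2w$, and call them the \emph{$w$-intervals}.

\subsection{Main results}
We answer Problem \ref{prob} for all manifolds in dimensions up to five, and for all hypersurfaces.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $\cU\subset\R^n$ be a smooth non-degenerate submanifold. Suppose that $n\le5$ or that $\cU$ is a hypersurface. Let $\psi:\N\to[0,\infty)$ be any function with $\sum_q\psi(q)^n<\infty$, and let $\bg\in\R^n$. Then $\cW(\psi,\bg)\cap\cU$ is null in $\cU$.
\end{theorem}

For instance, let $\mathcal Q\subset\N$ be any set with $\sum_{q\in\mathcal Q}q^{-\nu}<\infty$. Then, for almost every $\vect x\in\cU$, the inequality $\langle q\vect x\rangle<q^{-\nu/n}$ has finitely many solutions $q\in\mathcal Q$.

The essential case is that of a $C^{n+1}$ curve $\bphi:[0,1]\to\R^n$ with
\begin{equation}\label{eq:wr}
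\det\big(\bphi'(x),\dots,\bphi^{(n)}(x)\big)\ne0\qquad\text{for all }x\in[0,1].
\end{equation}
For curves we also obtain a statement for Hausdorff measures.

\begin{theorem}\label{thm:curve}
For $2\le n\le5$ there is $s_0<1$ with the following property. If $\bphi$ satisfies \eqref{eq:wr}, $s_0<s\le1$ and $\sum_qq^{1-s}\psi(q)^{n-1+s}<\infty$, then
\[
\mathcal H^s\big(\bphi^{-1}(\cW(\psi,\bg))\big)=0\qquad\text{for every }\bg\in\R^n.
\]
\end{theorem}

Both theorems follow from an estimate for arbitrary sets of denominators. Put
\[
E_q(H):=\{x\in[0,1]:\ \langle q\bphi(x)-\bg\rangle\le1/H\}.
\]

\begin{theorem}\label{thm:task}
For $2\le n\le5$ there is $c=c(n)>0$ with the following property. Let $\bphi$ satisfy \eqref{eq:wr}. Then, uniformly in $\bg$, in $Q,H\ge1$ and in $S\subset\N\cap[Q,2Q)$,
\[
m\Big(\bigcup_{q\in S}E_q(H)\Big)\ll\sharp S\cdot H^{-n}+Q^{-c}.
\]
\end{theorem}

Theorem \ref{thm:codim} gives a further application to manifolds of codimension at most four in any $\R^n$.

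\begin{remark}
The paper falls short of a full solution of Problem \ref{prob}. Curves in $\R^n$ with $n\ge6$ are not covered, for the reason given in Remark \ref{rem:six}. Nothing is proved here about the divergence half for non-monotonic $\psi$.
\end{remark}

\subsection{Pairs of points and the space of lattices}
We identify $h\in\Z^n$ with the function $h(x):=h\cdot\bphi(x)$, so that $h^{(j)}(x)=h\cdot\bphi^{(j)}(x)$.

As in \cite{BY}, we discard a small set of $x$ on which certain lattices are far out in the cusp. On the remaining set, Poisson summation bounds the measure of $E_q(H)$ by a main term and a sum of exponentials $e(qh(x))$ with $h'(x)$ small. The Cauchy--Schwarz inequality then removes the set $S$. What is left is to count the triples $(b,h,g)\in\Z^{2n+1}$ for which
\[
b-h(x)+g(y),\qquad h'(x),\qquad g'(y)
\]
are all small, on average over $(x,y)$. These triples are the short vectors of a lattice depending on $(x,y)$. We can no longer discard exceptional pairs $(x,y)$, so we need a bound for the mean number of short vectors. A bound valid for most pairs would not suffice.

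\subsection{The linearization technique}
We start from the method of Yang \cite{Yang}. On a short interval the curve of lattices is replaced by a unipotent orbit, and its sublattices are studied as vectors in exterior powers, decomposed under a copy of $\SL(2,\R)$. We combine this with the integral inequalities of Eskin, Margulis and Mozes \cite{EMM}.

The main point is the choice of $\SL(2,\R)$. We let it act on the first three jet coordinates only, and fix all the others. For this action the mean number of short vectors grows more slowly than any power, whatever the initial lattice is. This carries the count to a coarser scale, where it is controlled by conditions on $x$ and on $y$ separately. For $n=4,5$ we take a second step, with four coordinates and the square root of the count.

\subsection{The organization of the paper}
\begin{itemize}
\item In \S\ref{sec:prelim} we collect facts on Poisson summation, representations and lattices.
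\item In \S\ref{sec:moving} we prove the mean value estimate for lattices moving along a curve.
\item In \S\ref{sec:count} we count the dangerous triples. Proposition \ref{prop:count} is the main technical result.
\item In \S\ref{sec:proof} we prove Theorems \ref{thm:task} and \ref{thm:curve}, and then pass to general manifolds.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dual form of approximation}
Let $\bphi$ satisfy \eqref{eq:wr}, and let $M(x)$ be the matrix with columns $\bphi'(x),\dots,\bphi^{(n)}(x)$. There are continuous functions $c_j$ with
\begin{equation}\label{eq:ode}
\bphi^{(n+1)}=c_1\bphi'+\dots+c_n\bphi^{(n)}.
\end{equation}
For $q\in\N$ and $\vect p\in\Z^n$, put
\[
\bl(x)=\bl_{q,\vect p}(x):=M(x)^{-1}\big(q\bphi(x)-\bg-\vect p\big).
\]
Differentiating $M\bl$ gives
\begin{equation}\label{eq:ell}
\ell_1'=q-c_1\ell_n,\qquad\ell_j'=-\ell_{j-1}-c_j\ell_n\quad(2\le j\le n).
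\end{equation}
For $\vect L\in(0,\infty)^n$ write $\bl/\vect L=(\ell_j/L_j)_j$ and $\vol\vect L=L_1\cdots L_n$.

\begin{lemma}\label{lem:transport}
Let $Q\le q<2Q$ and $0<B\le H$. Suppose that $w:=(QB)^{-1/2}\le B/H$, and put
\[
\vect L(B):=(Qw,\ 1/B,\ 1/H,\dots,1/H).
\]
Then $1+\|\bl(x)/\vect L(B)\|\asymp1+\|\bl(y)/\vect L(B)\|$ whenever $|x-y|\ll w$.
\end{lemma}

\begin{proof}
The entries of $\vect L(B)$ satisfy $wq\le2L_1$, $wL_{j-1}\le L_j$ and $wL_n\le L_j$. By \eqref{eq:ell}, we have $w\|\bl'/\vect L(B)\|\ll1+\|\bl/\vect L(B)\|$. Now apply Gronwall's inequality.
\end{proof}

Choose a nonzero Schwartz function $\Omega_0\ge0$ on $\R^n$ with Fourier transform supported in $[-1,1]^n$. Let $\Omega$ and $\Omega_1$ be its convolutions with a Gaussian and with $(1+\|\cdot\|)^{-n-1}$, respectively. Their Fourier transforms are also supported in $[-1,1]^n$. The function $\Omega$ is Schwartz and strictly positive, and $\Omega_1\asymp(1+\|\cdot\|)^{-n-1}$.

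If $F$ is a Schwartz function or $F=\Omega_1$, Poisson summation gives
\begin{multline}\label{eq:poisson}
\frac1{\vol\vect L}\sum_{\vect p\in\Z^n}F\big(\bl_{q,\vect p}(x)/\vect L\big)\\
=|\det M(x)|\sum_{h\in\Z^n}\widehat F\big(L_1h'(x),\dots,L_nh^{(n)}(x)\big)\,e\big(qh(x)-h\cdot\bg\big).
\end{multline}

The next two estimates are standard.

\begin{lemma}\label{lem:sieve}
Let $\mu$ be a finite complex measure on $\R$ and let $Q\ge1$. Then
\[
\sum_{1\le q\le2Q}\Big|\int e(q\xi)\,d\mu(\xi)\Big|^2\ll Q\cdot(|\mu|\times|\mu|)\{(\xi,\xi'):\langle\xi-\xi'\rangle\le1/Q\}.
\]
\end{lemma}

\begin{proof}
Insert the weight $\Omega(q/Q)$, with $\Omega$ as above in dimension one. Extend the sum to $q\in\Z$ and expand the square. By Poisson summation, $\sum_q\Omega(q/Q)e(qt)$ is $O(Q)$ and vanishes unless $\langle t\rangle\le1/Q$.
\end{proof}

\begin{lemma}\label{lem:morse}
For $i=1,2$, let $F_i$ be a $C^2$ function on a closed interval $I_i\subset[0,1]$, with $|F_i''|\ge B/2$. Then the set of $(x,y)\in I_1\times I_2$ with $|F_1(x)-F_2(y)|\le1/Q$ has area $\ll(QB)^{-1}\log(2+QB)$.
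\end{lemma}

\begin{proof}
Let $x_i$ minimize $|F_i'|$ on $I_i$. Then $|F_i'(x)|\ge B|x-x_i|/2$, and $F_i$ is monotonic on each side of $x_i$. By symmetry, it suffices to treat the region $|x-x_1|\ge t:=|y-x_2|$. For fixed $y$, the relevant $x$ form a set of measure $\ll\min(1,(QBt)^{-1})$. Integrate over $0\le t\le1$.
\end{proof}

\subsection{Representations of $\SL(2,\R)$}\label{sec:rep}
Number the coordinates of $\R^D$ from $0$ to $D-1$, and let $1\le k<D$. Divide $\{0,\dots,k\}$ into \emph{blocks} of consecutive integers, not all of them singletons. Put
\[
\kappa_j:=(\text{midpoint of the block containing }j)-j,\qquad\kappa:=\sum_{j=0}^k\max(\kappa_j,0).
\]
If the only nontrivial block has three elements, then $\kappa=1$. If it has four elements, then $\kappa=2$.

Let $N$ be the matrix with $1$ in position $(j,j+1)$ when $j$ and $j+1$ lie in one block, and with zeros elsewhere. Define
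\[
u(s):=\exp(sN),\qquad a(R):=\operatorname{diag}(R^{\kappa_0},\dots,R^{\kappa_k},1,\dots,1).
\]
These are the images of the standard unipotent subgroup and of $\operatorname{diag}(R^{1/2},R^{-1/2})$ under a representation of $\SL(2,\R)$.

Indeed, a block with $\nu+1$ elements is the irreducible representation on polynomials $p$ of degree at most $\nu$, with coordinates $p^{(j)}(0)$. In these coordinates,
\begin{equation}\label{eq:poly}
\|a(R)u(s)p\|=\max_{0\le j\le\nu}R^{\nu/2-j}|p^{(j)}(s)|.
\end{equation}

\begin{lemma}\label{lem:vector}
Let $0<\beta\le1/\kappa$ and $R\ge1$. For every $r$ and every nonzero $\vect v\in\bigwedge^r\R^D$,
\[
\int_0^1\|a(R)u(s)\vect v\|^{-\beta}\,ds\ll\|\vect v\|^{-\beta},
\]
with a constant depending only on $D$.
\end{lemma}

\begin{proof}
The eigenvalues of $a(R)$ on $\bigwedge^r\R^D$ are at most $R^\kappa$. Hence every irreducible component has $\nu\le2\kappa$. It is therefore enough to treat \eqref{eq:poly} with $\|p\|=1$, $\nu\ge1$ and $\beta\nu\le2$.

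Factor $p(s)=c\prod_{i=1}^\nu(a_is+b_i)$ over $\mathbb C$, with $|a_i|+|b_i|=1$. In bounded degree, the norm of a product of polynomials is comparable to the product of their norms. Applying this to $p$ and to $z\mapsto p(s+z/R)$, we get $|c|\asymp1$ and, for $0\le s\le1$,
\[
\|a(R)u(s)p\|\asymp R^{\nu/2}\prod_{i=1}^\nu\big(|a_i|/R+|a_is+b_i|\big)\gg\prod_{i=1}^\nu\frac{1+R|s-s_i|}{R^{1/2}}.
\]
Here $s_i=\operatorname{Re}(-b_i/a_i)$ if $|a_i|\ge1/4$, and $s_i=0$ otherwise. Since
\[
\int_0^1R(1+R|s-s_i|)^{-2}\,ds\le2
\]
and $\beta\nu\le2$, H\"older's inequality completes the proof.
\end{proof}

\subsection{Lattices in $\R^D$}
Our lattices may have any covolume. For a subgroup $\Delta$ of a lattice $\Lambda\subset\R^D$, let $d(\Delta)$ be its Euclidean covolume in its span, with $d(\{0\})=1$. Put
\[
\alpha(\Lambda):=\sharp\big(\Lambda\cap[-1,1]^D\big).
\]
In terms of the successive minima $\lambda_i$ of $\Lambda$, Minkowski's second theorem gives
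\begin{equation}\label{eq:mink}
\alpha(\Lambda)\asymp\prod_{i=1}^D\max(1,\lambda_i^{-1})\asymp\max_\Delta d(\Delta)^{-1}.
\end{equation}
Any translate of a cube of side $O(1)$ contains $O(\alpha(\Lambda))$ points of $\Lambda$.

For primitive subgroups $\Delta,\Delta'$, let $\Delta\vee\Delta'$ be the smallest primitive subgroup containing both. Then (see \cite[Lemma 5.6]{EMM})
\begin{equation}\label{eq:submod}
d(\Delta\cap\Delta')\,d(\Delta\vee\Delta')\le d(\Delta)\,d(\Delta').
\end{equation}
For $0<\tau<1$ and $\Delta$ of rank $r$, put
\[
F_\tau(\Delta):=\tau^{r(D-r)}/d(\Delta),\qquad f_\tau(\Lambda):=\max_\Delta F_\tau(\Delta).
\]
Thus $f_\tau\asymp_\tau\alpha$. A bounded matrix with bounded inverse changes $f_\tau$ by a factor bounded independently of $\tau$.

The next lemma is a version of the argument of \cite[\S5]{EMM}. See also \cite{BQ}.

\begin{lemma}\label{lem:emm}
Let $0<\beta\le1/\kappa$. For every $R\ge1$ there is $\tau$ such that, for all lattices $\Lambda$,
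\[
\int_0^1f_\tau(a(R)u(s)\Lambda)^\beta\,ds\ll f_\tau(\Lambda)^\beta,
\]
with a constant depending only on $D$.
\end{lemma}

\begin{proof}
Choose $K>1$ such that $a(R)u(s)$ changes every $d(\Delta)$ by a factor between $1/K$ and $K$, for $0\le s\le1$. Take $\tau<K^{-2}$. Call a primitive subgroup $\Delta\subset\Lambda$ \emph{large} if $F_\tau(\Delta)\ge K^{-2}f_\tau(\Lambda)$. The maximum defining $f_\tau(a(R)u(s)\Lambda)$ is attained at the image of a large subgroup.

Suppose that $\Delta\ne\Delta'$ are large and have the same rank $r$. Then $\Delta\cap\Delta'$ and $\Delta\vee\Delta'$ have ranks $r-i$ and $r+i$ for some $i\ge1$. By \eqref{eq:submod},
\[
K^{-4}f_\tau(\Lambda)^2\le F_\tau(\Delta)F_\tau(\Delta')\le\tau^{2i^2}F_\tau(\Delta\cap\Delta')F_\tau(\Delta\vee\Delta')\le\tau^2f_\tau(\Lambda)^2,
\]
a contradiction. So there are at most $D+1$ large subgroups. Apply Lemma \ref{lem:vector} to each of them and add the results.
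\end{proof}

\section{Moving lattices}\label{sec:moving}

\begin{definition}
Let $1\le k<D$. Consider on $[0,1]$ the system
\[
v_j'=v_{j+1}\quad(0\le j<k),\qquad v_k'=\sum_{j=0}^k\tilde c_j(x)v_j,\qquad v_j'=0\quad(k<j<D),
\]
with continuous coefficients $\tilde c_j$. A \emph{moving lattice of order $k$} is a lattice in its space of solutions.

A \emph{box} is a tuple $\bt=(\theta_0,\dots,\theta_k)$ with $0<\theta_0\le\dots\le\theta_k$. Its \emph{ratios} are $\rho_j=\theta_j/\theta_{j+1}$, its \emph{width} is $w(\bt)=\min_j\rho_j$, and $\vol\bt=\theta_0\cdots\theta_k$.

Let $\Lambda(x;\bt)\subset\R^D$ be the lattice formed by the vectors
\[
\big(v_0(x)/\theta_0,\dots,v_k(x)/\theta_k,\ v_{k+1},\dots,v_{D-1}\big),
\]
and put $\alpha(x;\bt):=\alpha(\Lambda(x;\bt))$.
\end{definition}

Until Corollary \ref{cor:nondiv}, constants depend on $D$ and on a bound for the $\tilde c_j$, but not on the moving lattice.

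Let $w=w(\bt)$. As $x$ moves from $x_0$ to $x_0+ws$, the vectors of $\Lambda(x;\bt)$ are multiplied by a matrix $\Phi(s)$ with
\begin{equation}\label{eq:Phi}
\Phi(0)=I,\qquad\Phi'(s)=\Big(\sum_{j<k}\frac w{\rho_j}E_{j,j+1}+O(w)\Big)\Phi(s).
\end{equation}
Here the $E_{j,j+1}$ are matrix units, and the error term uses $\theta_j\le\theta_k$. Gronwall's inequality gives the following.

\begin{lemma}\label{lem:stable}
The matrices $\Phi(s)^{\pm1}$ are bounded for $|s|\ll1$. In particular, $\alpha(x;\bt)\asymp\alpha(y;\bt)$ when $|x-y|\ll w(\bt)$.
\end{lemma}

A box of width $w$ determines blocks: we put $j$ and $j+1$ in one block when $\rho_j=w$. With $\kappa_j$ and $\kappa$ as in \S\ref{sec:rep}, define
\[
\bt[R]:=(R^{\kappa_0}\theta_0,\dots,R^{\kappa_k}\theta_k).
\]
As $R$ grows from $1$, the ratios inside blocks are multiplied by $R$. The other ratios do not increase, and the volume does not change.

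We call $R\ge1$ \emph{admissible} if $wR\le1$ and all ratios of $\bt[R]$ are at least $wR$. In that case $\bt[R]$ is a box of width $wR$, and every number in $[1,R]$ is admissible.

\begin{proposition}\label{prop:flow}
Let $\bt$ be a box of width $w$, let $R$ be admissible, and let $0<\beta\le1/\kappa$. For every $\epsilon>0$ and every interval $J\subset[0,1]$ of length at least $wR$,
\[
\int_J\alpha(x;\bt)^\beta\,dx\ll_\epsilon R^\epsilon\int_J\alpha(x;\bt[R])^\beta\,dx.
\]
\end{proposition}

\begin{proof}
Let $R_0$ be a large number, and let $\tau$ be given by Lemma \ref{lem:emm} for $R_0$. Put
\[
w_i:=wR_0^i,\qquad\Lambda_i(x):=\Lambda(x;\bt[R_0^i]).
\]
Then $\Lambda_{i-1}(x)=a(R_0)\Lambda_i(x)$.

Suppose that $i\ge1$ and $R_0^{i+k+1}\le R$. By admissibility, $w_i\le R_0^{-k-1}$. Moreover, each ratio of $\bt[R_0^i]$ between two different blocks is at least $wR\ge R_0^{k+1}w_i$. So for the box $\bt[R_0^i]$, equation \eqref{eq:Phi} reads $\Phi'=(N+O(R_0^{-k-1}))\Phi$. Hence
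\[
\Phi(s)=u(s)+O(R_0^{-k-1})\qquad(0\le s\le1).
\]
Conjugation by $a(R_0)$ multiplies matrix entries by at most $R_0^k$. Therefore
\[
\Lambda_{i-1}(x_0+w_is)=\big(I+O(R_0^{-1})\big)\,a(R_0)u(s)\,\Lambda_i(x_0).
\]
For $J'=[x_0,x_0+w_i]\subset[0,1]$, Lemmas \ref{lem:emm} and \ref{lem:stable} now give
\[
\int_{J'}f_\tau(\Lambda_{i-1}(x))^\beta\,dx\ll w_i\,f_\tau(\Lambda_i(x_0))^\beta\ll\int_{J'}f_\tau(\Lambda_i(x))^\beta\,dx.
\]
Cover $J$ by such subintervals, with multiplicity at most two almost everywhere. We obtain
\[
\int_Jf_\tau(\Lambda_{i-1}(x))^\beta\,dx\le C\int_Jf_\tau(\Lambda_i(x))^\beta\,dx,
\]
where $C$ does not depend on $R_0$.

Fix $R_0$ with $R_0^\epsilon\ge C$. Let $i_1$ be the largest $i$ allowed above, or $0$ if there is none. Iterating up to $i_1$ costs a factor $C^{i_1}\le R^\epsilon$. Finally, $R/R_0^{i_1}\le R_0^{k+2}$, so $\alpha(\Lambda_{i_1}(x))\asymp_\epsilon\alpha(x;\bt[R])$. Since $f_\tau\asymp_\epsilon\alpha$, the proposition follows.
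\end{proof}

By \eqref{eq:ode}, the curve $\bphi$ defines two moving lattices with $D=k+1$:
\begin{equation}\label{eq:single}
\{(h',\dots,h^{(n)}):h\in\Z^n\},\qquad\{(b+h,h',\dots,h^{(n)}):(b,h)\in\Z^{n+1}\}.
\end{equation}
For these we need a weak form of quantitative non-divergence. Stronger estimates of this kind go back to \cite{KM}, and \cite{Ber12} treats analytic curves. We deduce what we need from Proposition \ref{prop:flow}.

\begin{corollary}\label{cor:nondiv}
Let $\beta_0=(n+1)^{-2}$. For either lattice in \eqref{eq:single}, every box $\bt$ and every $\lambda>0$,
\[
m\{x:\alpha(x;\bt)\ge\lambda(1+\vol\bt)\}\ll_\epsilon w(\bt)^{-\epsilon}\lambda^{-\beta_0}.
\]
\end{corollary}

\begin{proof}
We always have $\beta_0\le1/\kappa$. Apply Proposition \ref{prop:flow} on $[0,1]$ with the largest admissible $R$. The new box has width $1$ or has fewer blocks. After at most $n$ such steps we reach a box of width $1$, that is, a cube of the same volume. For that cube $\alpha\ll1+\vol\bt$, by \eqref{eq:wr}. The product of the numbers $R$ used is $1/w(\bt)$. Thus
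\[
\int_0^1\alpha(x;\bt)^{\beta_0}\,dx\ll_\epsilon w(\bt)^{-\epsilon}(1+\vol\bt)^{\beta_0},
\]
and Markov's inequality completes the proof.
\end{proof}

\section{Counting dangerous triples}\label{sec:count}

\begin{assumption}\label{ass}
We have $2\le n\le5$, the number $Q$ is large, and
\[
H^{n-1/16}\le Q\le H^{n^2}.
\]
\end{assumption}

Put $\eta:=1/320$ and
\begin{gather*}
T:=H^{(2n+1)/4},\qquad A:=H/T,\qquad B_*:=H/T^{1/2}=H^{(7-2n)/8},\\
w_0:=(QH)^{-1/2},\qquad w_*:=(QB_*)^{-1/2}.
\end{gather*}
From $Q\ge H^{n-1/16}$ we get
\begin{equation}\label{eq:par}
\frac1{Qw_0}=Hw_0\le A,\qquad\frac1Q\le\frac{A^2}H=H^{1/2-n},\qquad w_0\le w_*\le\frac{B_*}H.
\end{equation}
Since $n\le5$, we also have
\begin{equation}\label{eq:smallvol}
(B_*w_*)\,B_*\,H^{n-2}=H^{(10n-11)/16}Q^{-1/2}\le H^{-1/32}.
\end{equation}

We use two boxes with $n+1$ sides, the second only when $n=4,5$:
\begin{align*}
\bt^{(1)}&:=H\cdot(T^{-3/2},\,T^{-1},\,T^{-1/2},\,1,\dots,1),\\
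\bt^{(2)}&:=H\cdot(T^{-6/5},\,T^{-9/10},\,T^{-3/5},\,T^{-3/10},\,1,\dots,1).
\end{align*}
Their widths are $T^{-1/2}$ and $T^{-3/10}$, and both have volume $H^{n+1}T^{-3}$. Put $V_i:=\theta_1^{(i)}\cdots\theta_n^{(i)}$. Then
\begin{equation}\label{eq:V}
V_1=H^{(2n-3)/8},\qquad V_2=H^{(2n-9)/20},\qquad\theta_0^{(i)}AH^{n-1}=V_i^{-1}.
\end{equation}

\begin{definition}
A point $x\in[0,1]$ is \emph{generic} if the following conditions hold, for each $i$ in use.
\begin{enumerate}
\item[(G1)] No nonzero $h\in\Z^n$ has $|h'(x)|\le B_*w_*$, $|h''(x)|\le B_*$ and $|h^{(j)}(x)|\le H$ for $3\le j\le n$.
\item[(G2)] At most $H^\eta(1+V_i)$ vectors $h\in\Z^n$ have $|h^{(j)}(x)|\le\theta_j^{(i)}$ for $1\le j\le n$.
\item[(G3)] At most $H^\eta(1+V_i^{-1})$ vectors $(b,h)\in\Z^{n+1}$ have $|b+h(x)|\le\theta_0^{(i)}$, $|h'(x)|\le A$ and $|h^{(j)}(x)|\le H$ for $2\le j\le n$.
\end{enumerate}
Let $G$ be the set of generic points.
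\end{definition}

\begin{lemma}\label{lem:generic}
We have $m([0,1]\setminus G)\ll H^{-\eta\beta_0/2}$.
\end{lemma}

\begin{proof}
The sides in each of the three conditions are non-decreasing, and the widths are at least $H^{-O(1)}$. Conditions (G2) and (G3) are covered by Corollary \ref{cor:nondiv} and \eqref{eq:V}.

If (G1) fails, dilate its box by $\lambda=H^{1/(32n)}\ge H^\eta$. By \eqref{eq:smallvol}, the new box has $\vol\le1$. It contains at least $\lambda$ multiples of $h$, so Corollary \ref{cor:nondiv} applies again.
\end{proof}

\begin{definition}
Let $B_*\le B\le H$. A vector $h\in\Z^n$ is \emph{$B$-critical at $x$} if
\[
|h'(x)|\le A,\qquad B<|h''(x)|\le2B,\qquad|h^{(j)}(x)|\le H\quad(3\le j\le n).
\]
A triple $(b,h,g)\in\Z\times\Z^n\times\Z^n$ is \emph{$B$-dangerous at $(x,y)$} if $h$ is $B$-critical at $x$, $g$ is $B$-critical at $y$, and
\[
|b-h(x)+g(y)|\le1/Q.
\]
Let $\mathcal D_B(x,y)$ be the set of these triples.
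\end{definition}

\begin{proposition}\label{prop:count}
Let $X=G(2w_0)$ and $B_*\le B\le H$. Then
\[
\int_X\int_X\sharp\mathcal D_B(x,y)\,dx\,dy\ll Q^{-1}H^{n-1/40}\log Q.
\]
\end{proposition}

Fix $B$, and consider the box
\[
\bt^{(0)}:=(A^2/B,\ A,\ B,\ H,\dots,H).
\]
Since $AH=B_*^2$, we have $A/B\le B/H$. So the width of $\bt^{(0)}$ is $w:=A/B$.

For fixed $x$, the following functions of $y$, with $(b,h,g)\in\Z^{2n+1}$, form a moving lattice of order $n$ in $\R^{2n+1}$:
\begin{equation}\label{eq:pair}
\Big(b-h(x)+g(y),\ g'(y),\dots,g^{(n)}(y),\ \frac{h'(x)}{\theta_1^{(0)}},\dots,\frac{h^{(n)}(x)}{\theta_n^{(0)}}\Big).
\end{equation}
Denote its counting function by $\alpha_x(y;\bt)$.

\begin{lemma}\label{lem:key}
For $x\in G$ and every constant $C$,
\[
\int_{G(Cw)}\alpha_x(y;\bt^{(0)})\,dy\ll_CH^{19/40}.
\]
\end{lemma}

\begin{proof}
We first bound $\alpha_x(y;\bt^{(i)})$ pointwise for $i\ge1$. Let $y\in G$. By (G2) at $y$, there are at most $H^\eta(1+V_i)$ choices of $g$. For each of them, $(b,-h)$ lies in a translate of the region in (G3) at $x$. This leaves $O(H^\eta(1+V_i^{-1}))$ choices of $(b,h)$. By Lemma \ref{lem:stable}, it follows that
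\begin{equation}\label{eq:pointwise}
\alpha_x(y;\bt^{(i)})\ll H^{2\eta}\max(V_i,V_i^{-1})\qquad\text{if }\operatorname{dist}(y,G)\ll w(\bt^{(i)}).
\end{equation}

\emph{First step.} If $B=B_*$, then $\bt^{(0)}=\bt^{(1)}$. Otherwise the only nontrivial block of $\bt^{(0)}$ is $\{0,1,2\}$, so $\kappa=1$. The number $R=B/B_*$ is admissible, and $\bt^{(0)}[R]=\bt^{(1)}$.

Let $Y_1$ be the union of the $T^{-1/2}$-intervals meeting $G(Cw)$. It lies within $O(T^{-1/2})$ of $G$. Applying Proposition \ref{prop:flow} with $\beta=1$ on each of these intervals, we get
\begin{equation}\label{eq:step1}
\int_{G(Cw)}\alpha_x(y;\bt^{(0)})\,dy\ll H^\eta\int_{Y_1}\alpha_x(y;\bt^{(1)})\,dy.
\end{equation}
If $n\le3$, then by \eqref{eq:pointwise} and \eqref{eq:V} this is $O(H^{3\eta+3/8})$, which suffices.

\emph{Second step.} Let $n=4$ or $5$. The only nontrivial block of $\bt^{(1)}$ is $\{0,1,2,3\}$, so $\kappa=2$. The number $R=T^{1/5}$ is admissible, and $\bt^{(1)}[R]=\bt^{(2)}$.

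Let $Y_2$ be the union of the $T^{-3/10}$-intervals meeting $Y_1$. It lies within $O(T^{-3/10})$ of $G$. We use \eqref{eq:pointwise} with $i=1$, then Proposition \ref{prop:flow} with $\beta=1/2$, and then \eqref{eq:pointwise} with $i=2$:
\begin{align*}
\int_{Y_1}\alpha_x(y;\bt^{(1)})\,dy
&\ll H^\eta V_1^{1/2}\int_{Y_1}\alpha_x(y;\bt^{(1)})^{1/2}\,dy\\
&\ll H^{2\eta}V_1^{1/2}\int_{Y_2}\alpha_x(y;\bt^{(2)})^{1/2}\,dy\\
&\ll H^{3\eta}V_1^{1/2}\max(V_2,V_2^{-1})^{1/2}.
\end{align*}
By \eqref{eq:V}, we have $V_1\le H^{7/8}$ and $V_2=H^{\pm1/20}$. Hence \eqref{eq:step1} is $O(H^{4\eta+7/16+1/40})=O(H^{19/40})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Let $c_0>0$ be a small constant, and let $I,J$ be $c_0w$-intervals meeting $X$. By \eqref{eq:par} we have $w_0\le w$. So there is $x_I\in G$ within $O(w)$ of $I$, and $J\subset G(Cw)$ for a constant $C$. Let $\mathcal D(I,J)$ be the set of triples that are $B$-dangerous at some point of $I\times J$.

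We first count these triples. By \eqref{eq:par}, we have $1/Q\le A^2/B$. So at a point where a triple is dangerous, the vector \eqref{eq:pair}, normalized by $\bt^{(0)}$, has norm at most $2$. The roles of $(x,-h)$ and $(y,g)$ in this normalized vector are symmetric. Applying Lemma \ref{lem:stable} in each variable, we see that its norm is $O(1)$ at $(x_I,y)$ for every $y\in J$. Thus
\[
\sharp\mathcal D(I,J)\ll\frac1w\int_J\alpha_{x_I}(y;\bt^{(0)})\,dy.
\]
Summing over $J$ by Lemma \ref{lem:key}, and then over the $O(1/w)$ intervals $I$, we get
\[
\sum_{I,J}\sharp\mathcal D(I,J)\ll w^{-2}H^{19/40}.
\]

Now fix $(b,h,g)\in\mathcal D(I,J)$. By \eqref{eq:wr} we have $\|h\|\ll H$, so $|h'''|\ll H$. Since $wH\le B$ and $c_0$ is small, $|h''|\ge B/2$ throughout $I$. Likewise $|g''|\ge B/2$ throughout $J$. By Lemma \ref{lem:morse}, the triple is dangerous on a subset of $I\times J$ of area $O((QB)^{-1}\log Q)$.

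The integral in the proposition is therefore
\[
\ll\frac{H^{19/40}\log Q}{QBw^2}.
\]
Since $Bw^2=A^2/B\ge H^{1/2-n}$, this proves the claim.
\end{proof}

\begin{remark}\label{rem:six}
The next section needs an exponent smaller than $1/2$ in Lemma \ref{lem:key}. For $n\ge6$, the factor $V_1^{1/2}=H^{(2n-3)/16}$ alone exceeds $H^{1/2}$.
\end{remark}

\section{Proof of the main result}\label{sec:proof}

We begin with Theorem \ref{thm:task}. We may assume that $Q$ is large and that $\sharp S\le H^n$, as otherwise the bound is trivial.

We may also assume that $H\le H_0:=Q^{1/(n-1/16)}$. Indeed, for $H>H_0$ we have $E_q(H)\subset E_q(H_0)$, and $\sharp S\cdot H_0^{-n}\ll QH_0^{-n}$, which is a negative power of $Q$.

\subsection{The case where $H$ is small}
Suppose that $H\le Q^{1/n^2}$. By \eqref{eq:wr}, we have $\max_{1\le j\le n}|h^{(j)}(x)|\asymp\|h\|$. Van der Corput's lemma (see \cite[Chapter VIII]{Stein}) then gives
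\[
\int_0^1e(qh(x))\,dx\ll q^{-1/n}\qquad(h\in\Z^n\setminus\{0\}).
\]
By Poisson summation, for $q\in S$,
\[
m(E_q(H))\ll\int_0^1\sum_{\vect p}\Omega\big(H(q\bphi(x)-\bg-\vect p)\big)\,dx\ll H^{-n}\big(1+H^nQ^{-1/n}\big)\ll H^{-n}.
\]
Summing over $S$ proves Theorem \ref{thm:task} in this case.

\subsection{The generic case}
From now on Standing Assumption \ref{ass} holds. Let $q\in S$ and $X=G(2w_0)$. With $\vect L=\vect L(H)=(Qw_0,1/H,\dots,1/H)$, put
\[
Z_q(x):=\frac1{\vol\vect L}\sum_{\vect p}\Omega\big(\bl_{q,\vect p}(x)/\vect L\big).
\]

\begin{lemma}\label{lem:Z}
We have $m(E_q(H)\cap G)\ll H^{-n}\int_XZ_q(x)\,dx$.
\end{lemma}

\begin{proof}
Let $I$ be a $w_0$-interval meeting $G$, so that $I\subset X$. Suppose that $\|q\bphi(x)-\bg-\vect p\|\le1/H$ for some $x\in I$. Then $\|\bl(x)\|\ll1/H$. By Lemma \ref{lem:transport}, we have $\|\bl(y)/\vect L\|\ll1$ for all $y\in I$.

In particular, $\ell_1'\asymp Q$ on $I$ by \eqref{eq:ell}. So for this $\vect p$, the set of such $x$ has measure $O(1/(QH))$. Since $\Omega$ is positive and continuous,
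\[
m(E_q(H)\cap I)\ll\frac{\vol\vect L}{QH}Z_q(y)=w_0H^{-n}Z_q(y)\qquad\text{for all }y\in I.
\]
Average over $y\in I$ and sum over $I$.
\end{proof}

Fix a smooth compactly supported $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$. Expand $Z_q$ by \eqref{eq:poisson}. Insert the factors $\chi(h''(x)/B_*)$ and $1-\chi(h''(x)/B_*)$, and write accordingly
\[
Z_q=Z_q^{\mathrm{gen}}+Z_q^{\mathrm{dan}}.
\]
The first part can be estimated for each denominator separately.

\begin{proposition}\label{prop:gen}
For every $q\in S$, we have $\int_X|Z_q^{\mathrm{gen}}(x)|\,dx\ll1$.
\end{proposition}

\begin{proof}
Define $\Xi$ by
\[
\widehat\Xi(\xi)=\widehat\Omega(\xi_1,B_*\xi_2/H,\xi_3,\dots,\xi_n)\,\chi(\xi_2).
\]
Since $B_*\le H$, the support and each derivative of $\widehat\Xi$ are bounded uniformly. Hence $|\Xi|\ll(1+\|\cdot\|)^{-n-4}$.

Let $\vect L_*=\vect L(B_*)=(Qw_*,1/B_*,1/H,\dots,1/H)$. Let $\vect L'$ be the same tuple with first entry $Qw_0\le Qw_*$. By \eqref{eq:poisson},
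\[
|Z_q^{\mathrm{gen}}(x)|=\frac1{\vol\vect L'}\Big|\sum_{\vect p}\Xi(\bl(x)/\vect L')\Big|
\ll\frac1{\vol\vect L'}\sum_{\vect p}\Big(1+\frac{|\ell_1(x)|}{Qw_0}\Big)^{-2}t_{\vect p}(x)^{-n-2},
\]
where $t_{\vect p}(x):=1+\|\bl_{q,\vect p}(x)/\vect L_*\|$.

Let $J$ be a $w_*$-interval meeting $X$, and choose $x_J\in G$ within $O(w_*)$ of $J$. By Lemma \ref{lem:transport} and \eqref{eq:par}, we have $t_{\vect p}(x)\asymp t_{\vect p}(x_J)$ on $J$. We claim that
\[
\int_J\Big(1+\frac{|\ell_1(x)|}{Qw_0}\Big)^{-2}dx\ll w_0\,t_{\vect p}(x_J).
\]
If $|c_1\ell_n|\le Q/2$ on $J$, then $\ell_1'\ge Q/2$ there, and the integral is $O(w_0)$. Otherwise
\[
t_{\vect p}(x_J)\gg QB_*=w_*^{-2}\ge(H/B_*)^2\ge w_*/w_0,
\]
and the trivial bound $O(w_*)$ suffices. This proves the claim.

Since $w_0/\vol\vect L'=w_*/\vol\vect L_*$, we obtain
\[
\int_J|Z_q^{\mathrm{gen}}(x)|\,dx\ll\frac{w_*}{\vol\vect L_*}\sum_{\vect p}\Omega_1\big(\bl_{q,\vect p}(x_J)/\vect L_*\big).
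\]
Apply \eqref{eq:poisson} to the right side. As $1/(Qw_*)=B_*w_*$, condition (G1) at $x_J$ shows that only $h=0$ contributes. So the right side is $O(w_*)$. Summing over $J$ completes the proof.
\end{proof}

\subsection{Dangerous case}
We estimate the second part in mean square over all denominators.

\begin{proposition}\label{prop:dan}
If $\sharp S\le H^n$, then
\[
\sum_{q\in S}\Big|\int_XZ_q^{\mathrm{dan}}(x)\,dx\Big|\ll H^{n-1/80}(\log Q)^{3/2}.
\]
\end{proposition}

\begin{proof}
A vector $h$ contributing to $Z_q^{\mathrm{dan}}(x)$ satisfies
\[
|h'(x)|\le1/(Qw_0)\le A,\qquad|h''(x)|>B_*,\qquad|h^{(j)}(x)|\le H\quad(2\le j\le n).
\]
So it is $B$-critical at $x$ for exactly one of the $O(\log Q)$ numbers $B=2^iB_*\le H$ with $i\ge0$. Therefore
\[
\int_XZ_q^{\mathrm{dan}}(x)\,dx=\sum_B\Sigma_B(q),\qquad\Sigma_B(q):=\int_X\sum_h\omega_B(h,x)\,e(qh(x))\,dx.
\]
The coefficients $\omega_B(h,x)$ are $O(1)$, do not depend on $q$, and vanish unless $h$ is $B$-critical at $x$.

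Let $\mu$ be the image of the measure $\omega_B(h,x)\,dx$ on $\Z^n\times X$ under $(h,x)\mapsto h(x)$. Lemma \ref{lem:sieve} and Proposition \ref{prop:count} give
\[
\sum_{1\le q\le2Q}|\Sigma_B(q)|^2\ll Q\int_X\int_X\sharp\mathcal D_B(x,y)\,dx\,dy\ll H^{n-1/40}\log Q.
\]
By the Cauchy--Schwarz inequality,
\[
\sum_{q\in S}|\Sigma_B(q)|\ll H^{n-1/80}(\log Q)^{1/2}.
\]
Summing over $B$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:task}]
Lemmas \ref{lem:generic} and \ref{lem:Z} and Propositions \ref{prop:gen} and \ref{prop:dan} give
\[
m\Big(\bigcup_{q\in S}E_q(H)\Big)\ll H^{-\eta\beta_0/2}+\sharp S\cdot H^{-n}+H^{-1/80}(\log Q)^{3/2}.
\]
Since $H\ge Q^{1/n^2}$, the first and last terms are $O(Q^{-c})$ for some $c=c(n)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We may assume that $c\le1$. Put $s_0=1-c/2$. The hypothesis implies that $\psi(q)\to0$. Since $s>1/2$, replacing $\psi(q)$ by $\max(\psi(q),1/q)$ preserves the convergence of the series. So we may assume that $1/q\le\psi(q)\le1$.

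For powers of two $Q$ and $H$ with $1\le H\le2Q$, let
\[
S_{Q,H}:=\{q\in[Q,2Q):1/(2H)<\psi(q)\le1/H\},\qquad U_{Q,H}:=\bigcup_{q\in S_{Q,H}}E_q(H).
\]
Every point of $\bphi^{-1}(\cW(\psi,\bg))$ lies in some $U_{Q,H}$ for arbitrarily large $Q$.

The $1/(QH)$-neighborhood of $E_q(H)$ lies in $E_q(H/C)$ for a constant $C$. Apply Theorem \ref{thm:task} with $\max(1,H/C)$ in place of $H$, noting that $E_q(1)=[0,1]$. It shows that $U_{Q,H}$ can be covered by
\[
O\big(QH(\sharp S_{Q,H}\cdot H^{-n}+Q^{-c})\big)
\]
intervals of length $1/(QH)$. The sum of the $s$-th powers of their lengths, over all $Q\ge Q_0$ and all $H$, is
\[
\ll\sum_{q\ge Q_0}q^{1-s}\psi(q)^{n-1+s}+\sum_{Q\ge Q_0}Q^{2(1-s)-c}\log(2Q).
\]
This tends to $0$ as $Q_0\to\infty$.
\end{proof}

\subsection{General case}
Theorem \ref{thm:curve} applies to curves on any compact interval, after an affine change of parameter. We pass to manifolds by a fibering argument of Sprind\v zuk's type, cf.\ \cite[Appendix C]{Ber15} and \cite{Zhao}.

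\begin{proof}[Proof of Theorem \ref{thm:main} for $n\le5$]
Let $\vect f$ be a local parametrization of $\cU$ by an open subset of $\R^d$. Let $\vect x_0$ be a point where its derivatives of orders $1,\dots,l$ span $\R^n$. It suffices to show that $\vect f^{-1}(\cW(\psi,\bg))$ is null near $\vect x_0$.

Put $K=(l+1)^d$ and
\[
\boldsymbol\sigma(t):=\big(t^{K+(l+1)^{i-1}}\big)_{1\le i\le d}.
\]
Under this substitution, distinct monomials of degree at most $l$ become distinct powers of $t$, with exponents below $(l+1)K$. The Taylor remainder becomes $O(|t|^{(l+1)K})$. So no nonzero linear form in $\vect f(\vect x_0+\boldsymbol\sigma(t))-\vect f(\vect x_0)$ vanishes to infinite order at $t=0$.

Let $\mathrm{Wr}(\vect y,t)$ be the determinant \eqref{eq:wr} for the curve $t\mapsto\vect f(\vect y+\boldsymbol\sigma(t))$. In a suitable basis of $\R^n$, the coordinates of $\vect f(\vect x_0+\boldsymbol\sigma(t))-\vect f(\vect x_0)$ vanish at $0$ to distinct finite positive orders. The leading coefficient of $\mathrm{Wr}(\vect x_0,t)$ is then a nonzero multiple of their Vandermonde determinant.

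Thus some $t$-derivative of $\mathrm{Wr}$, possibly of order zero, is nonzero near $(\vect x_0,0)$. For each $\vect y$ near $\vect x_0$, the function $\mathrm{Wr}(\vect y,\cdot)$ therefore has finitely many zeros in a fixed interval around $0$.

By Theorem \ref{thm:curve} with $s=1$, for each such $\vect y$ we have $\vect f(\vect y+\boldsymbol\sigma(t))\notin\cW(\psi,\bg)$ for almost every $t$ in that interval. By Fubini's theorem, there are arbitrarily small $t$ for which this holds for almost every $\vect y$ in a fixed neighborhood of $\vect x_0$. The claim follows.
\end{proof}

Since $\psi$ is arbitrary, the conditions on some of the coordinates can be absorbed into $\psi$. This gives results in every dimension.

\begin{theorem}\label{thm:codim}
Let $1\le n-d\le4$, and let $\cU\subset\R^n$ be the graph of a smooth map $\vect f$ from an open subset of $\R^d$ to $\R^{n-d}$. Suppose that for almost every $\vect x$ there is $\vect v\in\R^d$ such that the directional derivatives
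\[
\partial_{\vect v}^2\vect f(\vect x),\ \dots,\ \partial_{\vect v}^{n-d+1}\vect f(\vect x)
\]
are linearly independent. If $\sum_q\psi(q)^n<\infty$, then $\cW(\psi,\bg)\cap\cU$ is null in $\cU$ for every $\bg$.
\end{theorem}

\begin{proof}
The condition is open in $(\vect x,\vect v)$ and invariant under scaling of $\vect v$. So we may work locally, with one primitive integer vector $\vect v$. An element of $\mathrm{GL}(d,\Z)$ acting on the first $d$ coordinates only changes $\bg$ and multiplies $\psi$ by a constant. Hence we may assume that $\vect v$ is the first basis vector, and that the condition holds on a closed cube.

Write $\vect x=(t,\vect y)$ with $\vect y\in\R^{d-1}$. Let $\bg'$ be the part of $\bg$ corresponding to $\vect y$, and let $\bg''$ be the rest. Define
\[
\psi_{\vect y}(q):=\begin{cases}\psi(q)&\text{if }\langle q\vect y-\bg'\rangle<\psi(q),\\0&\text{otherwise.}\end{cases}
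\]
Then
\[
\int\sum_q\psi_{\vect y}(q)^{n-d+1}\,d\vect y\ll\sum_q\psi(q)^n<\infty,
\]
so $\sum_q\psi_{\vect y}(q)^{n-d+1}$ converges for almost every $\vect y$.

The curve $t\mapsto(t,\vect f(t,\vect y))$ in $\R^{n-d+1}$ satisfies \eqref{eq:wr}. If $(t,\vect y,\vect f(t,\vect y))\in\cW(\psi,\bg)$, then $(t,\vect f(t,\vect y))\in\cW(\psi_{\vect y},\bg'')$. Theorem \ref{thm:curve} and Fubini's theorem complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for hypersurfaces]
After a permutation of the coordinates, $\cU$ is locally the graph of a smooth function $f$. At almost every point of the zero set of a smooth function, all its derivatives vanish. So non-degeneracy implies that the Hessian of $f$ is nonzero almost everywhere. At such a point, $\partial_{\vect v}^2f\ne0$ for some $\vect v$, and Theorem \ref{thm:codim} applies.
\end{proof}

\begin{thebibliography}{BVVZ17}

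\bibitem[BDV07]{BDV}
V.~Beresnevich, D.~Dickinson and S.~Velani, Diophantine approximation on planar curves and the distribution of rational points, \emph{Ann. of Math.} 166 (2007), 367--426.

\bibitem[BDY26]{BDY}
V.~Beresnevich, S.~Datta and L.~Yang, Weighted Diophantine approximation on manifolds, arXiv:2602.11045.

\bibitem[Ber12]{Ber12}
V.~Beresnevich, Rational points near manifolds and metric Diophantine approximation, \emph{Ann. of Math.} 175 (2012), 187--235.

\bibitem[Ber15]{Ber15}
V.~Beresnevich, Badly approximable points on manifolds, \emph{Invent. Math.} 202 (2015), 1199--1240.

\bibitem[BNY22]{BNY}
V.~Beresnevich, E.~Nesharim and L.~Yang, Winning property of badly approximable points on curves, \emph{Duke Math. J.} 171 (2022), 2841--2880.

\bibitem[BQ12]{BQ}
Y.~Benoist and J.-F.~Quint, Random walks on finite volume homogeneous spaces, \emph{Invent. Math.} 187 (2012), 37--59.

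\bibitem[BVVZ17]{BVVZ}
V.~Beresnevich, R.~C.~Vaughan, S.~Velani and E.~Zorin, Diophantine approximation on manifolds and the distribution of rational points: contributions to the convergence theory, \emph{Int. Math. Res. Not.} (2017), 2885--2908.

\bibitem[BY23]{BY}
V.~Beresnevich and L.~Yang, Khintchine's theorem and Diophantine approximation on manifolds, \emph{Acta Math.} 231 (2023), 1--30.

\bibitem[DRV91]{DRV}
M.~M.~Dodson, B.~P.~Rynne and J.~A.~G.~Vickers, Khintchine-type theorems on manifolds, \emph{Acta Arith.} 57 (1991), 115--130.

\bibitem[DS26]{DS}
S.~Datta and L.~Shao, Hyperplane winning for bad in manifolds, arXiv:2610.12037.

\bibitem[EMM98]{EMM}
A.~Eskin, G.~Margulis and S.~Mozes, Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture, \emph{Ann. of Math.} 147 (1998), 93--141.

\bibitem[Gal65]{Gal}
P.~X.~Gallagher, Metric simultaneous Diophantine approximation II, \emph{Mathematika} 12 (1965), 123--127.

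\bibitem[Hua20]{Huang}
J.-J.~Huang, Diophantine approximation on the parabola with non-monotonic approximation functions, \emph{Math. Proc. Cambridge Philos. Soc.} 168 (2020), 535--542.

\bibitem[KM98]{KM}
D.~Kleinbock and G.~Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, \emph{Ann. of Math.} 148 (1998), 339--360.

\bibitem[Sim18]{Sim}
D.~Simmons, Some manifolds of Khinchin type for convergence, \emph{J. Th\'eor. Nombres Bordeaux} 30 (2018), 175--193.

\bibitem[Ste93]{Stein}
E.~M.~Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\bibitem[VV06]{VV}
R.~C.~Vaughan and S.~Velani, Diophantine approximation on planar curves: the convergence theory, \emph{Invent. Math.} 166 (2006), 103--124.

\bibitem[Wu26]{Wu}
C.~Wu, $\mathbf{Bad}(\mathbf r;\mathbf s)$ is hyperplane absolute winning, arXiv:2609.22016.

\bibitem[Yan19]{Yang}
L.~Yang, Badly approximable points on manifolds and unipotent orbits in homogeneous spaces, \emph{Geom. Funct. Anal.} 29 (2019), 1194--1234.

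\bibitem[Zha26]{Zhao}
Z.~C.~Zhao, Non-degeneracy and fibering with applications to Diophantine approximation, arXiv:2610.10799.

\end{thebibliography}
\end{document}
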